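\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem{goal}{Goal}
\newcommand{\eps}{\epsilon}
\newcommand{\mst}{\mathrm{MST}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\E}{\mathbb{E}}

\title{Past the Lightness Barrier:\\ Approximating TSP in Minor-Free Graphs in $2^{O(1/\eps)}\mathrm{poly}(n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Efficient approximation schemes for the Traveling Salesperson Problem (TSP) in weighted planar and minor-free graphs are built on light spanners, and the lightness enters the exponent of the running time. The dependence on $\eps$ is $2^{O(1/\eps^2)}$ for planar graphs (Klein, 2005) and $2^{\tilde O(1/\eps^3)}$ for minor-free graphs (Le and Solomon). Le and Solomon also proved that their lightness bound is tight, so better spanners cannot help.

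We remove the dependence on lightness altogether. For every fixed $h$ we prove the following.
\begin{itemize}
\item TSP in edge-weighted $K_h$-minor-free graphs has a deterministic $(1+\eps)$-approximation running in time $2^{O(1/\eps)}n^{O(1)}$.
\item After its edge weights are decreased by a random amount of expected total $\eps\cdot w(\mst)$, every such graph embeds into graphs of treewidth $O(1/\eps)$ with expected stretch $1+\eps$. This treewidth bound is optimal, already for grids.
\end{itemize}
\end{abstract}

\section{Introduction}

Given a connected graph $G=(V,E,w)$ with nonnegative edge weights, TSP asks for a closed walk of minimum weight through all the vertices. This problem has motivated much of the work on \emph{light spanners}: subgraphs that preserve distances up to a factor of $1+\eps$ and whose \emph{lightness}, their weight divided by $w(\mst)$, is small.

\paragraph{TSP via light spanners.} The first approximation schemes for planar graphs took time $n^{O(1/\eps)}$ in the unweighted case~\cite{GKP95} and $n^{O(1/\eps^2)}$ in the weighted case~\cite{AGKKW98}. Klein~\cite{Klein08} introduced the method that is now standard, and Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK11} extended it to minor-free graphs. One computes a spanner of lightness $\lambda$, contracts an $\eps/\lambda$ fraction of its weight to reach treewidth $O(\lambda/\eps)$, and solves the contracted instance exactly. The running time is $2^{O(\lambda/\eps)}n^{O(1)}$.

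In planar graphs $\lambda=O(1/\eps)$, which gives Klein's bound of $2^{O(1/\eps^2)}n$. In minor-free graphs, Borradaile, Le and Wulff-Nilsen~\cite{BLW17} proved $\lambda=\tilde O(1/\eps^3)$. Le and Solomon~\cite{LS23} improved this to $\tilde O(1/\eps^2)$, which gives time $2^{\tilde O(1/\eps^3)}n^{O(1)}$.

\paragraph{The lightness barrier.} Le and Solomon also showed that lightness $\Omega(1/\eps^2)$ is necessary, even for treewidth $4$. They pointed out that a faster scheme must therefore use a different method. In contrast, the dependence $2^{O(1/\eps)}$ is known for \emph{unweighted} planar graphs~\cite{Klein08} and for the Euclidean plane~\cite{KNW21}.

\begin{question}\label{q:main}
Does TSP in weighted minor-free graphs, or even in weighted planar graphs, have a $(1+\eps)$-approximation running in time $2^{O(1/\eps)}n^{O(1)}$?
\end{question}

\subsection{Research Agenda: From Light Spanners to Discounted Hosts}

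Stochastic embeddings into low-treewidth graphs offer a route that avoids spanners~\cite{CLPP23,CCCLPP25}. Very recently Le~\cite{Le26} embedded minor-free graphs into treewidth $O(\log n/\eps)$ with expected stretch $1+\eps$. This bound is optimal, and it yields an $n^{O(1/\eps)}$-time scheme. So embeddings have the right dependence on $\eps$ but necessarily lose a factor of $\log n$. Spanners avoid the $\log n$ but necessarily lose in $\eps$.

TSP tolerates two kinds of error: a multiplicative error on each edge, and a global additive error of $\eps\cdot w(\mst)$. The following notion allows both at once.

\begin{definition}[Discounted host]
A \emph{discounted host} of $G=(V,E,w)$ is a pair $(w',H)$. Here $w'$ is a weight function with $0\le w'\le w$, and $H$ is a weighted graph with $V\subseteq V(H)$ such that $d_H(u,v)\ge d_{(V,E,w')}(u,v)$ for all $u,v\in V$. Its \emph{discount} is $\sum_{e\in E}(w(e)-w'(e))$.
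\end{definition}

\begin{goal}\label{goal}
Determine the least treewidth of random discounted hosts with expected stretch $1+\eps$ and expected discount $\eps\cdot w(\mst)$.
\end{goal}

\subsection{Our Contribution}

Throughout, $h\ge 4$ is fixed. Hidden constants, including the degrees of polynomials, depend only on $h$. We answer Question~\ref{q:main} affirmatively.

\begin{theorem}\label{thm:tsp}
Given an $n$-vertex edge-weighted $K_h$-minor-free graph and $\eps\in(0,1)$, one can deterministically compute a $(1+\eps)$-approximate TSP tour in time $2^{O(1/\eps)}n^{O(1)}$. The same holds for spanning walks with two prescribed endpoints.
\end{theorem}

For example, a $(1+1/\log n)$-approximation takes polynomial time. Theorem~\ref{thm:tsp} follows from the first of the next two theorems, which together settle Goal~\ref{goal}.

\begin{theorem}\label{thm:host}
Given an $n$-vertex edge-weighted $K_h$-minor-free graph $G$ and $\eps\in(0,1)$, one can compute in time $(n/\eps)^{O(1)}$ a list of discounted hosts, each with a tree decomposition of width $O(1/\eps)$, such that a uniformly random member $(w',H)$ satisfies:
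\begin{enumerate}[label=(\arabic*),noitemsep]
\item the expected discount is at most $\eps\cdot w(\mst)$;
\item $\E[d_H(u,v)]\le(1+\eps)d_G(u,v)$ for all $u,v\in V$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lb}
For every small $\eps>0$ there is an unweighted grid for which every distribution satisfying (1) and (2) contains a host of treewidth $\Omega(1/\eps)$.
\end{theorem}

We claim optimality only for the treewidth. Marx~\cite{Marx07} ruled out time $2^{O((1/\eps)^{1-\gamma})}n^{O(1)}$ for planar TSP, for all $\gamma>0$. His bound assumes the Exponential Time Hypothesis, a refutation of which was announced in 2026 (see the references of~\cite{Bartlmae26}). Our polynomial factor is larger than Klein's linear one, and we do not treat Subset TSP.

\subsection{Our Framework: Technical and Conceptual Highlights}

Call a connected simple graph $G=(V,E,w)$ on $N$ vertices \emph{normalized} if its weights lie in $\{1,\dots,N\}$ and it has a spanning tree $F$ of unit-weight edges. For a subgraph $S$ and an edge set $Z$, let $d_{S,Z}$ denote distance in $S$ when the edges of $Z$ are given weight zero.

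\begin{definition}[Layout]
A \emph{layout} of a normalized graph consists of a subgraph $S\supseteq F$, called the \emph{skeleton}, a set $Z\subseteq E$, and a tree decomposition of $S$. Its \emph{width} is the largest number of components of $(V,Z)$ that meet one bag. The \emph{gap} of an edge $uv\in E$ is
\[
\gap(uv)=\min_{\text{bags }X}\big(d_{S,Z}(u,X)+d_{S,Z}(v,X)\big).
\]
\end{definition}

Our framework is summarized by the following theorem.

\begin{theorem}\label{thm:frame}
Let $G$ be normalized and $K_h$-minor-free, let $x\colon E\to\mathbb{Q}_{\ge0}$, and put $W=N+\sum_e x_ew(e)$. For every sufficiently large integer $k$, one can compute in polynomial time a layout of width $O(k)$ with
\[
w(Z)+\sum_{e\in E}x_e\,\gap(e)=O(W/k).
\]
\end{theorem}

A recursion on balanced separators naturally pays $W/k$ at each of its $\log n$ levels. We have to pay $W/k$ only once.

\paragraph{Prices.} We lower a \emph{price} $\tau$ geometrically. At price $\tau$, a separator may use $O(k)$ components of $Z$ and may cost $O(k\tau)$. An object of size $s$, such as an edge or a cluster, is hit with probability about $\min(s,\tau)/(k\tau)$, and it then costs about $\min(s,\tau)$. Summed over all prices, this is $O(s/k)$. So we need a clustering whose sizes, summed over \emph{all} scales, total $O(W)$.

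\paragraph{Cables.} Long thin parts of the graph obstruct this, because they have the same total size at every scale. These are the parts on which the lower bound of~\cite{LS23} is built. We call them \emph{cables}. A cable can be \emph{sealed}, that is, detached from the rest of the graph except at two points, at a cost that may be far below its length. We construct a hierarchy in which the sealing costs of cables and the sizes of all other clusters sum to $O(W)$.

\paragraph{Borrowed ideas.} The hierarchy adapts the potential function and augmented diameter of Le and Solomon~\cite{LS23}, which build on~\cite{BLW17}. Proving a weighted statement and then applying minimax follows Le~\cite{Le26}. Portals and patching are due to Arora~\cite{Arora98} (see also~\cite{RS98,KNW21}), and separators that become small after a cheap contraction appear in~\cite{AGKKW98}. Our separator combines the two-level cut of Lipton and Tarjan~\cite{LT79} with the path separators of Abraham and Gavoille~\cite{AG06}.

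\section{Preliminaries}

A $K_h$-minor-free simple graph on $m$ vertices has $O(m)$ edges~\cite{Thomason84}. It has a tree decomposition of width $O(\sqrt m)$, computable in polynomial time~\cite{AST90}. We use two further results.

\begin{theorem}[Abraham and Gavoille~\cite{AG06}]\label{thm:AG}
Let $D$ be a connected $K_h$-minor-free graph with positive edge lengths and nonnegative vertex weights $\mu$. One can find in polynomial time $p=O(1)$ paths $P_1,\dots,P_p$ such that:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $P_j$ is a shortest path in an induced subgraph $D_j$ that contains every vertex outside $P_1,\dots,P_{j-1}$;
\item every component of $D-\bigcup_jP_j$ has weight at most $\frac23\mu(D)$.
\end{enumerate}
\end{theorem}

The theorem is stated in~\cite{AG06} for unit vertex weights, with $\frac12$ in place of $\frac23$. To obtain our version, normalize $\mu(D)=1$ and attach $\lfloor 10(|V(D)|+2p)\mu(v)\rfloor$ leaves to each vertex $v$.

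\begin{theorem}[Schierreich and Such\'y~\cite{SS22}, using~\cite{BCKN15}]\label{thm:dp}
Given a weighted graph with a tree decomposition of width $t$, a shortest walk between two given (possibly equal) vertices that visits a given vertex set can be found in time $2^{O(t)}n^{O(1)}$.
\end{theorem}

\section{A Treewidth Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Take the $m\times m$ grid with $m=\lfloor c/\eps\rfloor$, for a small constant $c$. Let $\Delta$ denote the discount. Call an edge \emph{shrunk} if $w'(e)<0.9$; there are at most $10\Delta$ such edges.

If no shrunk edge lies within two hops of an edge $uv$, then $d_H(u,v)\ge w'(uv)$. Hence $\sum_{uv\in E}(1-d_H(u,v))_+=O(\Delta)$. By (1) and (2), some outcome therefore satisfies
\[
\Delta+\sum_{uv\in E}(d_H(u,v)-1)_+=O(\eps m^2)=O(cm).
\]
In this outcome, only $O(cm)$ edges are shrunk or have $d_H(u,v)>1.1$. For small $c$ we can choose $q=\Omega(m)$ rows and $q$ columns that are at least three hops from all these edges, with no two rows and no two columns adjacent.

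Replace each edge of a chosen row or column by a shortest path in $H$. If the images of two rows met, then some vertices $u,v$ of these rows would have $d_H(u,v)\le1.1$, although their $w'$-distance is at least $1.8$. So the row images are disjoint, and likewise the column images. Every row image meets every column image. The unions of one row image and one column image thus form a bramble of order at least $q$, and $H$ has treewidth at least $q-1$~\cite{ST93}.
\end{proof}

\part{Our Framework: Applications}

\section{Discounted Hosts and TSP}

\begin{lemma}\label{lem:host}
Given a layout of width $t$, one can build a graph $H$ on $V$, with a tree decomposition of width at most $t$, such that $d_H\ge d_{G,Z}$ and $d_H(u,v)\le w(uv)+2\gap(uv)$ for every $uv\in E$.
\end{lemma}
\begin{proof}
Consider the equivalence relation generated by the pairs of vertices that share a bag and lie in the same component of $(V,Z)$. The bags meeting a class form a subtree, and each bag meets at most $t$ classes. Choose a leader in each class. Join two leaders if their classes meet a common bag, and join every other vertex to its leader. Weight these edges by $d_{G,Z}$.

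The resulting graph $H$ has the stated width, and $d_H=d_{G,Z}$ on pairs that share a bag. In particular $d_H\le d_{S,Z}$. If $u',v'$ are the bag vertices realizing $\gap(uv)$, then
\[
d_H(u,v)\le\gap(uv)+d_{G,Z}(u',v')\le w(uv)+2\gap(uv).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:host}]
Suppose first that $G$ is normalized, and let $k=\Theta(1/\eps)$. For a layout, put $g_0=w(Z)/N$ and $g_e=\gap(e)/w(e)$ for $e\in E$. Given a probability vector $p$ on $\{0\}\cup E$, apply Theorem~\ref{thm:frame} with $x_e=Np_e/w(e)$. Then $W\le2N$, so the layout satisfies $\sum_ip_ig_i=O(1/k)$. All its values $g_i$ lie in $[0,N]$.

Now use multiplicative weights. Start with weight $1$ on every index. In each of $T=\lceil kN\log_2(|E|+1)\rceil$ iterations, take $p$ proportional to the weights, compute a layout, and multiply weight $i$ by $1+g_i/N$. The total weight grows by a factor of $1+O(1/(kN))$ per iteration, and $1+z\ge2^z$ on $[0,1]$. So the average of each $g_i$ over the $T$ layouts is $O(1/k)$. By Lemma~\ref{lem:host} and the triangle inequality, the corresponding graphs $H$ have average stretch $1+O(1/k)$ on every pair. The average of $w(Z)$ is $O(N/k)$.

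For general $G$, we may assume $w(\mst)>0$. Put $\eta=\eps\, w(\mst)/n$ and normalize as follows.
\begin{itemize}[noitemsep]
\item Contract the MST edges of weight at most $\eta$, and discard loops and heavier parallel edges. All remaining edges have weight more than $\eta$.
\item Round all weights up to multiples of $\eps\eta$, and take $\eps\eta$ as the unit. This loses a factor of at most $1+\eps$.
\item Subdivide the MST edges into unit edges, and discard edges heavier than this tree.
\end{itemize}
The result is normalized and $K_h$-minor-free. It has $N=O(n/\eps^2)$ vertices, and $N$ units amount to $O(w(\mst))$.

For each graph $H$ obtained above, attach every original vertex to its image by a zero-weight edge. Set $w'=0$ on the contracted edges and $w'=w$ on the discarded ones. For any other edge $e$, let $w'(e)$ be the minimum of $w(e)$ and the rounded weight of the part of $e$ outside $Z$. Then $(w',H)$ is a discounted host with discount at most $\eps\,w(\mst)+w(Z)$. Rescaling $\eps$ by a constant completes the proof.
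\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
For each host $(w',H)$ on the list, use Theorem~\ref{thm:dp} to find a shortest tour of $V$ in $H$. Visit $V$ in the same order along $w'$-shortest paths of $G$; the $w'$-weight of this walk is no larger. While some edge is used at least three times, delete two of its copies. This preserves connectivity and degree parities.

The resulting tour has $w$-weight at most the weight of the tour in $H$ plus twice the discount. On average over the list this is at most $(1+\eps)\mathrm{OPT}+2\eps\,w(\mst)\le(1+3\eps)\mathrm{OPT}$. Return the best tour and rescale $\eps$. The same argument applies with prescribed endpoints.
\end{proof}

\part{Our Framework: The Proof}

In this part $G$, $F$, $x$, $W$ and $k$ are as in Theorem~\ref{thm:frame}.

\section{The Cluster Hierarchy}\label{sec:hier}

Let $L_i=26^i$, and let $\delta\le1/12$ be a small positive constant depending on $h$. The level-$i$ \emph{clusters} partition $V$ into connected sets, and each has a \emph{potential} $\Phi(C)\in[L_i,13L_i]$. The level-$0$ clusters are the single vertices, with potential $1$.

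An edge is \emph{$i$-short} if it lies in $F$ or has weight at most $\delta L_i$. The $i$-short edges between two level-$i$ clusters, if there are any, form a \emph{link}. It is a \emph{tree link} if it contains an edge of $F$. The clusters and links form a $K_h$-minor-free graph $G_i$, which is connected by its tree links. Each link $a$ has a cost $c(a)\ge0$, defined in Section~\ref{sec:links}. The analysis in Section~\ref{sec:cluster} holds for arbitrary costs.

The \emph{weight} of a subgraph of $G_i$ is the sum of the potentials of its clusters. Its \emph{diameter} is the maximum, over pairs of its clusters, of the least weight of a path joining them inside it. The \emph{augmented diameter} is defined in the same way, with each non-tree link adding $\delta L_i$ to a path.

\subsection{Constructing Level-$(i+1)$ Clusters}\label{sec:cluster}

Write $L=L_{i+1}$, so every level-$i$ potential is at most $L/2$. If $G_i$ has weight less than $2L$, we form a single cluster, the \emph{root}, and stop. Otherwise we take four steps.

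\paragraph{Step 1: special clusters.} A cluster is \emph{branching} if it has at least three neighbors in $G_i$. Let $B$ consist of the branching clusters and their neighbors. The \emph{special} clusters are those in $B$, those with only one tree link, and one more arbitrary cluster. Every other cluster has exactly two links, both of them tree links. So the non-special clusters induce disjoint paths.

\paragraph{Step 2: cables.} On each maximal such path of weight more than $5L$, greedily choose \emph{pivot} clusters whose removal leaves subpaths of weight between $2L$ and $5L$. At each pivot, \emph{cut} the cheaper of its two links. The cuts divide the path into segments of weight between $2L$ and $6L$.

Each segment between two cuts becomes a level-$(i+1)$ cluster, called a \emph{cable}. The first and last segments become \emph{atoms}. So does each maximal path of weight at most $5L$.

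\paragraph{Step 3: stars.} Choose a maximal set of branching clusters at pairwise hop distance at least $3$. A breadth-first search from this set in $G_i[B]$ partitions $B$ into connected atoms of hop radius at most $3$, called \emph{stars}. Each star contains its center and all neighbors of its center. Each special cluster outside $B$ is an atom by itself. Every atom has diameter at most $6L$.

\paragraph{Step 4: groups.} Every component of $G_i$ minus the cables has weight at least $2L$, since it is all of $G_i$ or contains a first or last segment. As long as possible, grow a new group from unused atoms, adding one adjacent atom at a time and stopping once the weight reaches $2L$. Such a group has diameter at most $8L$.

The leftover components have weight less than $2L$. Attach each to an adjacent group. The groups now have diameter at most $12L$, and they are the remaining level-$(i+1)$ clusters.

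\medskip
For every new cluster $C$, including the root, let $\Phi(C)$ be the maximum of $L$ and the augmented diameter of the subgraph of $G_i$ induced by its children. A path of weight at most $12L$ has at most $12\cdot26$ links, so $\Phi(C)\le12L+12\delta L\le13L$. The root and each cable have $O(1)$ children.

Call a cluster \emph{busy} if its parent is not a cable. Let $n_i$ be the number of busy level-$i$ clusters plus the number of links incident to them. Every non-tree link is incident to a busy cluster.

\begin{lemma}\label{lem:busy}
$\sum_in_iL_i=O(N)$.
\end{lemma}
\begin{proof}
Consider a level $i$ at which Steps 1--4 are run, and let $q_i=|B|$. By sparsity, $O(q_i)$ links join two branching clusters. All other clusters have at most two links, so the degrees of the branching clusters sum to $O(q_i)$.

The number of leaves of a connected graph is at most $2$ plus the sum of its degrees that exceed two. Applying this to the tree links shows that there are $O(q_i+1)$ special clusters, with $O(q_i+1)$ incident links. Hence there are $O(q_i+1)$ maximal paths in Step 2, and each puts $O(1)$ clusters into atoms. So $n_i=O(q_i+1)$, with a constant independent of $\delta$.

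Let $\Phi_i$ be the total potential at level $i$. The potential of a cable equals its weight. For a group $C$, let $Q$ be a minimum-weight path realizing its diameter, and let $X$ be a star in $C$.
\begin{itemize}[noitemsep]
\item $Q$ is an induced path, so it misses the center of $X$ or one of its neighbors.
\item $X$ has diameter at most $7\cdot13L_i$, so $Q$ contains at most $91$ clusters of $X$.
\end{itemize}
Thus $Q$ misses at least $|X|/92$ clusters of $X$. So the diameter of $C$ is at most its weight minus $L_i/92$ for each child in $B$. The same bound holds for $L$, which is at most half the weight of $C$.

Non-tree links add at most $\delta L_in_i$ to the potentials in total. For small enough $\delta$ we get
\[
\Phi_{i+1}\le\Phi_i-\frac{q_iL_i}{92}+\delta L_in_i\le\Phi_i-\frac{(q_i-1)L_i}{200}.
\]
Let $I$ be the level just below the root. Then $L_I\le\Phi_I\le N+\sum_{i<I}L_i/200$, so $L_I\le2N$. Summing the displayed inequality gives $\sum_{i<I}(q_i+1)L_i=O(N)$. Finally, $n_I=O(1)$.
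\end{proof}

\subsection{Links and the Skeleton}\label{sec:links}

Each link $a$ has a \emph{representative} edge $r(a)\in a$. The skeleton $S$ consists of $F$ and all representatives. The next lemma, for a level-$(i+1)$ cluster, uses only representatives of levels up to $i$.

\begin{lemma}\label{lem:path}
Any two vertices of a cluster $C$ are joined by a path $\pi$ in $S[C]$ with the following property. For every partition of $C$ into clusters of the hierarchy, $\pi$ visits distinct parts $A_1,\dots,A_p$ in turn, through edges $e_1,\dots,e_{p-1}$, where
\[
\sum_j\Phi(A_j)\le\Phi(C)\qquad\text{and}\qquad\sum_jw(e_j)\le\Phi(C).
\]
In particular, $w(\pi)\le\Phi(C)$.
\end{lemma}
\begin{proof}
Take a path of least augmented weight among the children of $C$. Realize each tree link by an edge of $F$ and each other link by its representative, and recurse inside the children. By induction, $\sum_j\Phi(A_j)+\sum_{e_j\notin F}w(e_j)\le\Phi(C)$. Both bounds follow, because edges of $F$ have weight $1$ and potentials are at least $1$.
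\end{proof}

We also give each link a set $Z(a)\subseteq E(S)$. For $e\in a$, let $\off_a(e)$ be the sum, over both ends of $e$, of the $d_{S,Z(a)}$-distance to the end of $r(a)$ in the same cluster. We maintain two properties.
\begin{enumerate}[label=(L\arabic*),noitemsep]
\item $w(Z(a))+\sum_{e\in a}x_e\off_a(e)\le c(a)$.
\item $\off_a(e)=0$ for every skeleton edge $e\in a$.
\end{enumerate}

A level-$0$ link is a single edge of $F$. It represents itself, with $Z(a)=\emptyset$ and $c(a)=0$.

A level-$(i+1)$ link $a$ is the union of $m\ge0$ level-$i$ links $a_1,\dots,a_m$ and a set $a^*$ of edges that are not $i$-short. If $m=0$, choose $r(a)\in a^*$ arbitrarily and put $Z(a)=\emptyset$. Otherwise put $r(a)=r(a_1)$. In this case $Z(a)$ consists of the sets $Z(a_j)$ together with the paths of Lemma~\ref{lem:path} from the ends of each $r(a_j)$, $j\ge2$, to the corresponding ends of $r(a_1)$. In both cases, set
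\begin{equation}\label{eq:c}
c(a)=\sum_{j}c(a_j)+26L_{i+1}\Big((m-1)_++\sum_{e\in a^*}x_e\Big).
\end{equation}
Properties (L1) and (L2) follow by induction. For (L2), note that an edge outside $F$ can join the skeleton only at the level where it first becomes short.

\begin{lemma}\label{lem:links}
We have $w(S)=O(N)$. The costs of the links cut in Step 2, over all levels, sum to $O(W)$.
\end{lemma}
\begin{proof}
A new representative at level $i$ has weight at most $L_i$ and belongs to a non-tree link. There are at most $n_i$ such links, so Lemma~\ref{lem:busy} bounds $w(S)$.

Call the second term of~\eqref{eq:c} the \emph{new cost} of $a$. Two cables are joined by at most one level-$i$ link. So if $m\ge2$, every $a_j$ is incident to a busy cluster, and the terms $(m-1)_+$ contribute $O(\sum_in_iL_i)$ in total. An edge $e$ lies in a set $a^*$ at most once, and then $L_{i+1}=O(w(e))$. Hence the total new cost is $O(W)$.

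At each pivot, the cut link costs no more than the uncut one, and the uncut one lies inside a level-$(i+1)$ cluster. Distinct pivots have distinct uncut links. By~\eqref{eq:c}, each unit of new cost is carried by at most one link per level, until that link falls inside a cluster. So the uncut links have total cost $O(W)$.
\end{proof}

\subsection{Sealing a Cable}

Put $y_e=x_e+1$ for $e\in E(S)$ and $y_e=x_e$ otherwise. Then $\sum_ey_ew(e)=O(W)$. The \emph{gates} $\Gamma(C)$ of a cluster $C$ are its vertices incident to skeleton edges that leave $C$. The root has no gates, and a singleton $\{v\}$ has the gate $v$.

\begin{lemma}\label{lem:seal}
Each cable $C$ has a set $Z(C)\subseteq E(S)$ and a number $\kappa(C)\ge1$ such that $\Gamma(C)$ meets at most two components of $(V,Z(C))$ and
\[
w(Z(C))+\sum_{uv\in E:\ u\in C,\ v\notin C}x_{uv}\,d_{S,Z(C)}(u,\Gamma(C))\le\kappa(C).
\]
Moreover, $\sum_C\kappa(C)=O(W)$.
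\end{lemma}
\begin{proof}
Let $C$ have level $i+1$. The $i$-short edges leaving $C$ form two cut links $a,a'$. Let $E_C$ be the set of the other edges leaving $C$, and let $z$ be the end of $r(a)$ in $C$. Let $Z(C)$ consist of $Z(a)$, $Z(a')$, and a path of Lemma~\ref{lem:path} from $z$ to each skeleton edge in $E_C$. Put
\[
\kappa(C)=1+c(a)+c(a')+13L_{i+1}\sum_{e\in E_C}y_e .
\]
The first two assertions follow from (L1), (L2) and Lemma~\ref{lem:path}.

There are at most $N$ cables, and each cut link borders at most two. An edge $e$ lies in sets $E_C$ only at levels with $\delta L_i<w(e)$, and at most twice per level. So it contributes $O(y_ew(e))$ in total. Lemma~\ref{lem:links} completes the proof.
\end{proof}

\section{Constructing the Layout: Proof of Theorem~\ref{thm:frame}}

We start with $Z=\emptyset$ and keep a running \emph{cost} that pays for $w(Z)$ and for the gaps. To \emph{seal} a cable $C$ is to add $Z(C)$ to $Z$, at cost $\kappa(C)$. A cable is \emph{thin} if $\kappa(C)\le\Phi(C)$; only thin cables will be sealed. The root and the sealed cables are called \emph{domains}.

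\subsection{Items and Mass}

There are two kinds of \emph{items}.
\begin{itemize}
\item Each cluster $A$ with a parent $C$ is an item of multiplicity $1$. Its size $\beta(A)$ is $\kappa(C)$ if $C$ is a thin cable, and $\Phi(C)$ otherwise. Its \emph{home} is $C$, and its \emph{location} is any fixed vertex of $A$.
\item Each end $u$ of an edge $e$ is an item of multiplicity $y_e$ and size $w(e)$. Its home is the lowest cluster containing both ends of $e$, and its location is $u$.
\end{itemize}

The \emph{value} of an item is its multiplicity times its size. A cable $C$ has $O(1)$ children, each of size at most $\kappa(C)$. So the total value is $O(W)$, by Lemmas~\ref{lem:busy} and~\ref{lem:seal}.

At \emph{price} $\tau>0$, an item of multiplicity $y$ and size $s$ has \emph{mass} $y\min(1,s/\tau)^2$. Every item satisfies
\begin{equation}\label{eq:mass}
\tau\cdot\mathrm{mass}_\tau\le\mathrm{value}\qquad\text{and}\qquad\sum_{\tau\in2^{\mathbb Z}}\tau\cdot\mathrm{mass}_\tau\le4\cdot\mathrm{value}.
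\end{equation}
An item \emph{belongs to} the lowest domain among its home and the ancestors of its home.

\paragraph{Initial sealing.} Go through the thin cables bottom-up. Seal $C$ if the items that would then belong to $C$ have total mass more than $k$ at price $\kappa(C)$. By~\eqref{eq:mass}, these items have total value more than $k\kappa(C)$. No item is counted twice, so this step costs $O(W/k)$. It has the following consequence.
\begin{quote}
$(\ast)$ If a thin cable $C$ is sealed later, its items have total mass at most $k$ at every price $\tau\ge\kappa(C)$.
\end{quote}

\subsection{Pieces and Rounds}

We run one round for each price $\tau=\tau_0,\tau_0/2,\dots,1,1/2$, where $\tau_0$ is the least power of two exceeding the total value.

A cluster is \emph{small} if $\Phi\le\tau$, and \emph{big} otherwise. It is \emph{eligible} if it is a singleton, a sealed cable, or a thin cable with $\kappa\le\tau$. The \emph{nodes} of a domain $R$ are its maximal eligible proper descendants. They partition $R$.

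Nodes are \emph{live} until we \emph{kill} them, after which they are \emph{dead}. Killing a node seals it if it is an unsealed cable, which creates a new domain. A dead node remains a node at all later prices. When the price is halved, a live node that is no longer eligible is replaced by its maximal eligible descendants, which are live. We may also \emph{retire} non-skeleton edges, once their gaps are paid for.

The live nodes of each domain $R$ are partitioned into \emph{pieces}. Each piece also has a family of disjoint \emph{hubs}. A hub is a union of dead nodes of $R$, and its gates are the gates of those nodes. We maintain two invariants.
\begin{enumerate}[label=(I\arabic*)]
\item Each hub is connected in $G$. Its gates meet at most two components of $(V,Z)$, and only one if the hub contains a small node.
\item If an unretired edge of $G[R]$ has one end in a live node of a piece, then its other end is in a live node or a hub of the same piece.
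\end{enumerate}

The \emph{graph} of a piece has its live nodes and hubs as vertices, joined by the unretired edges of $G$. By (I1) it is $K_h$-minor-free. The \emph{mass} of a piece is the total mass of the items that belong to $R$ and are located in its live nodes. A new domain starts as one piece without hubs.

The following lemma is proved in Section~\ref{sec:split}.

\begin{lemma}\label{lem:split}
There is a constant $c_0$ with the following property. Suppose a piece has mass at most $4k^2$ and at most $k^2$ hubs. At cost $O(k\tau)$, we can kill nodes, retire edges, and create or merge hubs, preserving (I1) and (I2), so that:
\begin{enumerate}[label=(\arabic*),noitemsep]
\item at most $c_0k$ hubs are \emph{marked}, they contain all newly killed nodes, and the unmarked hubs are unchanged;
\item after deleting the marked hubs, each component of the graph of the piece has at most a quarter of the original mass and at most a quarter of the original hubs;
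\item for each newly retired edge $uv$, the cost includes $x_{uv}(d_S(u,u')+d_S(v,v'))$ for some gates $u',v'$ of marked hubs.
\end{enumerate}
\end{lemma}

\paragraph{A round.} We \emph{split} every piece of mass more than $k^2$ by Lemma~\ref{lem:split}. Each resulting component that has a live node becomes a new piece. Its hubs are its own unmarked hubs together with all the marked hubs. Marks are then erased.

Assume $k\ge2c_0$. By induction, each piece has at most $2c_0k\le k^2$ hubs. At the end of each round, every piece has mass at most $k^2$; for the domains created during the round, this is $(\ast)$. Halving the price multiplies masses by at most $4$, and at price $\tau_0$ the total mass is at most $1$. So Lemma~\ref{lem:split} always applies.

Let $M(\tau)$ be the total mass of all items. At the start of a round, each item counts toward at most one piece. So at most $M(\tau)/k^2$ pieces are split, and by~\eqref{eq:mass} all rounds together cost
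\[
\sum_\tau O(k\tau)\cdot\frac{M(\tau)}{k^2}=O(W/k).
\]

\subsection{The Tree Decomposition}

At price $1/2$, every node is a singleton or a sealed cable, because $\kappa\ge1$. Each live node is itself an item of mass $1$. So each final piece has at most $k^2$ live nodes, and their graph has a tree decomposition of width $O(k)$. Replace each node in these bags by its gates, and add the gates of all hubs of the piece to every bag.

For each piece that was split, create one bag holding the gates of all its hubs just after the split. Attach to it the decompositions of the resulting pieces. A hub is only ever passed from a piece to its sub-pieces, so the bags containing any given gate form a subtree.

This defines a decomposition $\mathcal T_R$ for each domain $R$. It has the following property.
\begin{quote}
$(\ast\ast)$ If an unretired edge joins two final nodes $A,A'$ of $R$, then some bag of $\mathcal T_R$ contains $\Gamma(A)\cup\Gamma(A')$.
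\end{quote}
To see this, apply (I2) to the last piece in which an end of the edge is live. Either that piece is final, or both ends lie in its hubs after it is split.

Add $\Gamma(R)$ to every bag of $\mathcal T_R$. For each sealed cable $A$ that is a node of $R$, attach $\mathcal T_A$ to a bag of $\mathcal T_R$ containing $\Gamma(A)$. Since $\Gamma(R)\cap A\subseteq\Gamma(A)$, the only vertices of $A$ that appear in $\mathcal T_R$ are its gates, and these lie in every bag of $\mathcal T_A$.

Skeleton edges are never retired, and the ends of a skeleton edge between two nodes are gates. So by $(\ast\ast)$ we obtain a tree decomposition of $S$. Each bag consists of the gates of $O(k)$ hubs, singletons and sealed cables. By (I1) and Lemma~\ref{lem:seal}, the width of the layout is $O(k)$.

The gap of a retired edge is paid for by Lemma~\ref{lem:split}(3). Any other edge $uv$ joins two final nodes $A\ni u$ and $A'\ni v$ of the lowest domain containing it. By $(\ast\ast)$,
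\[
\gap(uv)\le d_{S,Z}(u,\Gamma(A))+d_{S,Z}(v,\Gamma(A')).
\]
Each term is zero for a singleton. Otherwise it was paid for, with multiplier $x_{uv}$, when the node was sealed. Hence $w(Z)+\sum_ex_e\gap(e)=O(W/k)$. All steps take polynomial time. This proves Theorem~\ref{thm:frame}.\qed

\section{Splitting a Piece: Proof of Lemma~\ref{lem:split}}\label{sec:split}

Fix the piece, its domain $R$, and the price $\tau$. The \emph{residual graph} is the current graph of the piece with its marked hubs deleted.

Define $\lambda(A)=\min(\Phi(A),\tau)$ for a node, $\lambda=\tau$ for a hub, and $\lambda(e)=\min(w(e),\tau)$ for an edge. An edge $e$ between vertices $A,A'$ of the graph of the piece has \emph{length}
\[
\len(e)=\lambda(A)+\lambda(e)+\lambda(A').
\]

Besides marking existing hubs, we use two operations. Both preserve (I1) and (I2).

\paragraph{Killing a big live node.} The node becomes a new marked hub. It is eligible, so this costs at most $\tau$.

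\paragraph{Fusing a path.} Let $A_1,\dots,A_p$ be small nodes, each live in the piece or contained in one of its hubs, with consecutive nodes joined by edges $e_1,\dots,e_{p-1}$ of $G$. Kill the live ones; by thinness this costs at most $\sum_j\Phi(A_j)$. Add the edges $e_j$ to $Z$. Inside each $A_j$, add to $Z$ at most three paths of Lemma~\ref{lem:path}, connecting its gates and the ends of $e_{j-1}$ and $e_j$.

Finally, merge the $A_j$ and all hubs containing them into one marked hub. By (I1), all its gates lie in one component of $(V,Z)$. The cost is at most $4\sum_j\Phi(A_j)+\sum_jw(e_j)$.

\subsection{Cutting at a Level}

A proper descendant of $R$ is \emph{visible} if it is a node or a small ancestor of a node. A visible cluster is \emph{top} if its parent is $R$ or is big. Put $b(A)=\tau$ if $A$ is top. Otherwise put $b(A)=\Phi(C)$, where $C$ is the parent of $A$; then $C$ is visible and $b(A)\le b(C)$. In all cases $\min(\Phi(A),\tau)\le b(A)\le\tau$.

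\begin{claim}\label{clm:sums}
$\sum_Ab(A)^2+\sum_ey_e\lambda(e)^2=O(k^2\tau^2)$, where $A$ ranges over the visible clusters made of live nodes of the piece, and $e$ ranges over the edges between its live nodes.
\end{claim}
\begin{proof}
The domain $R$ has $O(1)$ children. Any other visible cluster $A$ has a parent $C$ that is not eligible. So either $C$ is not a thin cable and $\beta(A)=\Phi(C)$, or $\Phi(C)\ge\kappa(C)=\beta(A)>\tau$. In both cases $b(A)=\min(\beta(A),\tau)$.

Thus, apart from $O(1)$ terms of size $\tau^2$, each term is $\tau^2$ times the mass of a distinct item counted in the piece. The piece has mass at most $4k^2$.
\end{proof}

\begin{lemma}\label{lem:level}
Let $D$ be a union of components of the residual graph, and let $f\colon V(D)\to\mathbb R$ be $1$-Lipschitz with respect to $\len$. Let $J$ be an interval of length $k\tau$. At cost $O(k\tau)$, and marking $O(k)$ more hubs, we can ensure for some $\theta\in J$ that no residual edge of $D$ joins $\{f<\theta\}$ to $\{f\ge\theta\}$.
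\end{lemma}
\begin{proof}
Choose $\theta\in J$ uniformly at random. Call a visible cluster \emph{intact} if it consists of live nodes of $D$ at the start. Clusters are connected by skeleton edges, and these are never retired. So a visible cluster that contains a live node of $D$ is intact or contains a dead node.

By Lemma~\ref{lem:path}, $f$ varies by at most $3b(A)$ on an intact cluster $A$. Call $A$ \emph{active} if one of its nodes, its \emph{witness}, satisfies $|f-\theta|\le3b(A)$. This has probability $O(b(A)/(k\tau))$. If an active cluster is not top and its parent is intact, then the parent is active too.

\smallskip\noindent\emph{Step 1.} Mark every hub of $D$ with $|f-\theta|\le7\tau$. There are at most $k^2$ hubs, so $O(k)$ are marked in expectation.

\smallskip\noindent\emph{Step 2.} Process the active clusters top-down, skipping those that already contain a dead node. Let $A$ be the current one.
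\begin{itemize}
\item If $A$ is top, make its witness a new marked hub, by killing it if it is big and by fusing a one-node path if it is small.
\item Otherwise its parent $C$ contains a dead node, because $C$ is not intact or was processed earlier. Follow the path of Lemma~\ref{lem:path} in $C$ from the witness toward a dead node. Stop at the first dead node, and fuse this path.
\end{itemize}
In the second case, the last node lies in a hub of the piece, by (I2). If this hub was unmarked at the start, it is a vertex of $D$ within length $3\Phi(C)+\tau\le4\tau$ of the witness. So it was marked in Step 1, and the fusion does not increase the number of marked hubs.

In both cases the cost is $O(b(A))$. By Claim~\ref{clm:sums}, the expected cost of Step 2 is $O(\sum_Ab(A)^2/(k\tau))=O(k\tau)$. Top clusters have $b(A)=\tau$, so the expected number of new hubs is $O(k)$. Every active cluster now contains a dead node.

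\smallskip\noindent\emph{Step 3.} While some residual edge $e=uv$ joins $\{f<\theta\}$ to $\{f\ge\theta\}$, proceed as follows.

If an endpoint $A$ of $e$ had the largest of the three terms in $\len(e)$, then $|f(A)-\theta|\le3\lambda(A)$. It would then have been marked or killed. So both endpoints are live nodes, and $\len(e)\le3\lambda(e)$. In particular, $e$ reaches this step with probability at most $3\lambda(e)/(k\tau)$.

Let $A$ be the lowest visible cluster containing $u$ with $b(A)\ge\lambda(e)$. It exists because top clusters have $b=\tau$. The node of $u$ satisfies $|f-\theta|\le3\lambda(e)\le3b(A)$, so $A$ is active or not intact. Either way, $A$ contains a dead node. Hence $A$ is a proper ancestor of the node of $u$. By minimality, $\Phi(A)<\lambda(e)$.

Follow the path of Lemma~\ref{lem:path} in $A$ from $u$ until it first enters a dead node. It enters at a gate $u'$ with $d_S(u,u')\le\lambda(e)$. As in Step 2, $u'$ lies in a marked hub. Find $v'$ for $v$ in the same way.
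\begin{itemize}[noitemsep]
\item If $e$ is not in the skeleton, retire it, at cost at most $2x_e\lambda(e)$.
\item If $e$ is in the skeleton, fuse the path from $u$ to $u'$, at cost $O(\lambda(e))$. This kills the node of $u$.
\end{itemize}
In both cases $e$ leaves the residual graph at cost $O(y_e\lambda(e))$. By Claim~\ref{clm:sums}, the expected cost of Step 3 is $O(k\tau)$.

\smallskip
So the expectation of the cost divided by $\tau$, plus the number of newly marked hubs, is $O(k)$. The outcome changes at only polynomially many values of $\theta$, so we can find a good value deterministically.
\end{proof}

\subsection{Balancing}

\begin{lemma}\label{lem:halve}
Let $D$ be a component of the residual graph, with nonnegative vertex weights $\mu$. At cost $O(k\tau)$, and marking $O(k)$ more hubs, we can ensure that every residual component inside $D$ has weight at most $\frac23\mu(D)$.
\end{lemma}
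\begin{proof}
Apply Theorem~\ref{thm:AG} to $D$ with the lengths $\len$, obtaining paths $P_j$ and subgraphs $D_j$. These paths may be too long to remove, so we remove only a short part of each.

Call a residual component inside $D$ \emph{heavy} if its weight exceeds $\frac23\mu(D)$. There is at most one. For $j=1,\dots,p$ in turn, we ensure that the heavy component, if there is one, avoids $P_1,\dots,P_j$. By Theorem~\ref{thm:AG}(ii), no heavy component remains at the end.

Suppose that the heavy component $D'$ avoids $P_1,\dots,P_{j-1}$ but meets $P_j$. Then $D'$ is a connected subgraph of $D_j$. Let $f$ be the distance in $D_j$ from the first vertex of $P_j$. It is finite and $1$-Lipschitz on $D'$.

Let $t$ be a $\mu$-median of $f$ on $D'$. Apply Lemma~\ref{lem:level} to $D'$ with the interval $[t-k\tau,t]$. Then apply it to what remains of $D'$ with the interval $(t,t+k\tau]$. The sets $\{f<t\}$ and $\{f>t\}$ each have at most half the weight of $D'$. So a heavy component must now lie in $\{|f-t|\le k\tau\}$.

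Since $P_j$ is a shortest path in $D_j$, its vertices with $|f-t|\le k\tau$ form a subpath of length at most $2k\tau$. This subpath contains $O(k)$ hubs, big nodes, and edges of weight more than $\tau$. Mark these hubs, and kill those big nodes that are still live.

Deleting these hubs, big nodes and edges from the subpath leaves $O(k)$ paths of small nodes. Fuse each of them. On these paths $\lambda$ agrees with $\Phi$ and $w$, so the total cost is $O(k\tau)$. A heavy component now avoids $P_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let the weight $\mu$ of a live node be its fraction of the mass of the piece. Let the weight of a hub be the reciprocal of the number of hubs. The total weight is at most $2$.

Apply Lemma~\ref{lem:halve} to any residual component of weight more than $1/4$, until there is none. This takes $O(1)$ applications. The total cost is $O(k\tau)$ and $O(k)$ hubs are marked, which gives (1) and (2). Edges are retired only in Step 3 of Lemma~\ref{lem:level}, which gives (3).
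\end{proof}

\end{document}
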